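\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\Deg}{\operatorname{Deg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Generic regularity of the contact zone in elasticity]{Generic regularity of the contact zone in the Signorini problem of linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a smooth isotropic elastic body in $\R^3$, of arbitrary shape and with variable Lam\'e moduli, in frictionless contact with a rigid obstacle. We prove that for a generic smooth obstacle the free boundary has no degenerate points, so that the contact zone is bounded by $C^{1,\alpha}$ curves.

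More precisely, on each compact part of the contact surface, the exceptional obstacles have codimension at least one in a fixed finite-dimensional space of perturbations, and almost every perturbation of a loading path has only finitely many degenerate points in space-time. The Lam\'e system has no comparison principle. We use instead a weighted positivity inequality for the half-Laplacian, applied to the difference of two solutions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation of the problem}

Press an elastic body against a smooth rigid obstacle. Is the region where they touch bounded by regular curves? This is the free boundary question in Signorini's problem, whose solvability was established by Fichera \cite{Fic}. The answer cannot be positive for all obstacles: an unloaded body separated from the obstacle by a smooth gap $g\ge0$ touches it on $\{g=0\}$, which can be any closed set. One should therefore ask, as Schaeffer \cite{Sch} did for the classical obstacle problem, whether the answer is positive \emph{generically}.

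The regularity of the displacement was studied by Kinderlehrer \cite{Kin} and by Schumann \cite{Schu}, who proved that it is $C^{1,\alpha}$ through a pseudodifferential reduction to the boundary. For a homogeneous body with a flat face, Andersson \cite{And} obtained the optimal $C^{1,1/2}$ estimate and the regularity of the free boundary near its \emph{regular} points; see also R\"uland and Shi \cite{RS2}. These results do not rule out the remaining, \emph{degenerate}, points.

Generic regularity has been studied for scalar equations. Schaeffer's conjecture was proved by Monneau \cite{Mon} in the plane, and by Figalli, Ros-Oton and Serra \cite{FRS} up to dimension four. For the scalar thin obstacle problem, Fern\'andez-Real and Ros-Oton \cite{FR} showed that the degenerate set is generically small, and Fern\'andez-Real and Torres-Latorre \cite{FT} that it is generically empty up to dimension four. Carducci and Colombo \cite{CC} treat the fractional obstacle problem.

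All these works use the maximum principle to produce ordered families of solutions. In elasticity, the scalar model is exact for a homogeneous half-space. For a curved or inhomogeneous body, the operator relating displacement to pressure contains in addition a nonlocal term of order zero, which has no sign and is not smoothing. To our knowledge generic regularity was open for such bodies, and the purpose of this paper is to prove it.

\subsection{Setting of the study}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected $C^\infty$ domain with outer normal $\nu$, and let $d:=n-1$. The Lam\'e moduli $\lambda,\mu\in C^\infty(\overline\Omega)$ satisfy $\mu>0$ and $n\lambda+2\mu>0$. We fix two nonempty open sets $\Gamma_0,\Sigma\subset\partial\Omega$ with disjoint closures. The body is clamped on $\Gamma_0$ and may touch the obstacle on $\Sigma$. We assume that
\begin{equation}\label{lcf}
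\text{the metric induced on $\Sigma$ is locally conformally flat.}
\end{equation}
\emph{For $n=3$ this is no restriction}, since every smooth surface has isothermal coordinates.

Let $\V:=\{V\in H^1(\Omega;\R^n): V=0\text{ on }\Gamma_0\}$ and $TV:=V\cdot\nu|_\Sigma$. With $e(V)$ the symmetric gradient, set
\[
\E(U,V):=\int_\Omega \lambda\operatorname{div}U\operatorname{div}V+2\mu\,e(U):e(V).
\]
By Korn's inequality, $\|V\|_\V:=\E(V,V)^{1/2}$ is equivalent to the $H^1$ norm. The obstacle is described by its initial gap $g\in C^5(\partial\Omega)$. The displacement $U$ is the unique solution of
\begin{equation}\label{sig}
\min\big\{\E(V,V)\ :\ V\in\V,\ TV\le g\text{ on }\Sigma\big\}.
\end{equation}
Smooth body forces can be included: subtracting the solution of the unconstrained problem only changes $g$ by a smooth function.

The traction of $U$ on $\Sigma$ has the form $-p\nu$, where $p$ is the contact pressure. Together with the final gap $u:=g-TU$, it satisfies
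\[
u\ge0,\qquad p\ge0,\qquad up=0\qquad\text{on }\Sigma.
\]
Both functions are continuous (Lemma \ref{reg}). The free boundary is the boundary in $\Sigma$ of the contact zone $\{u=0\}$. One of its points $x$ is \emph{regular} if
\[
\limsup_{r\downarrow0}\ r^{-3/2}\sup_{|X-x|<r}u(X)>0.
\]
Near such a point the contact zone is the subgraph of a $C^{1,\alpha}$ function, for some $\alpha>0$. The other free boundary points are called \emph{degenerate}, and we denote their set by $\Deg(g)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $n=3$, or let $n\ge4$ and assume \eqref{lcf}. For every compact set $K\subset\Sigma$ there is a space $\mathcal W\subset C^\infty(\partial\Omega)$ of finite dimension $N$, depending only on the body and on $K$, with the following properties.

(a) For every $g\in C^5(\partial\Omega)$, the set
\[
\{\varphi\in\mathcal W:\ \Deg(g+\varphi)\cap K\ne\emptyset\}
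\]
has locally finite $(N-1)$-dimensional Hausdorff measure.

(b) For every Lipschitz path $[0,1]\ni t\mapsto g^t\in C^5(\partial\Omega)$ and almost every $\varphi\in\mathcal W$, the set
\[
\{(t,x)\in[0,1]\times K:\ x\in\Deg(g^t+\varphi)\}
\]
is finite.

(c) The set of $g$ with $\Deg(g)\cap K=\emptyset$ contains an open dense subset of $C^\infty(\partial\Omega)$. Consequently $\Deg(g)=\emptyset$ for a residual set of $g\in C^\infty(\partial\Omega)$.
\end{theorem}

In words, a generic contact zone that stays away from $\partial\Sigma$ consists, when $n=3$, of finitely many pieces bounded by finitely many $C^{1,\alpha}$ Jordan curves. During a generic loading process this picture fails only at finitely many points and instants. Some exceptions are unavoidable, since the contact zone has to be born.

\subsection{Open questions}

We obtain $C^{1,\alpha}$ curves and do not address their higher regularity. It would also be natural to remove \eqref{lcf} when $n\ge4$. General anisotropic materials seem to require a different idea, because Proposition \ref{key} depends on the exact form of the half-Laplacian.

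\subsection{Structure of the proof and organisation of the paper}

A degenerate point has $d$ degrees of freedom, and we show that it imposes $d+1$ conditions on the data. To do so we take two solutions, translate them so that their degenerate points coincide, and estimate their difference.

Section \ref{s2} reduces the problem to a scalar one on $\Sigma$. In Section \ref{s3} we prove a weighted inequality for the half-Laplacian. It controls the affine part of the right-hand side of the equation for the difference, using only the sign condition $(u_1-u_2)(p_1-p_2)\le0$.

This sign condition is the one behind Monneau's monotonicity formula \cite{Mon}. Weighted positivity inequalities go back to Maz'ya, and were studied for fractional Laplacians by Eilertsen \cite{Eil}. The subtraction of a Taylor polynomial against a very singular weight is familiar from Carleman estimates \cite{JK}. A related sign property underlies the frequency gap of Franceschini and Savin \cite{FS}.

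In Section \ref{s4} we choose the perturbations so that the response of the rest of the body can be absorbed. Section \ref{s5} concludes the proof, and the appendix contains the pseudodifferential estimates and auxiliary proofs.

\section{Preliminaries}\label{s2}

We write $|D|:=(-\Delta)^{1/2}$ on $\R^d$, and $B_r$ for balls of $\R^d$ centered at $0$. For an affine function $\ell$ we set $|\ell|:=|\ell(0)|+|\nabla\ell|$.

\subsection{Known results}

We use the following facts about the scalar thin obstacle problem in the half-ball $B_1^+\subset\{(X,s)\in\R^d\times(0,\infty)\}$.

\begin{proposition}[\cite{ACS,CSS,GPS,GR,RS1}]\label{known}
Let $W\in H^1(B_1^+)$ be harmonic and satisfy $\min\{W-\psi,-\partial_sW\}=0$ weakly on $B_1\times\{0\}$.

(i) If $\psi\in C^{1,3/4}(B_1)$, then
$\|W\|_{C^{1,1/2}(B_{1/2}^+)}\le C\big(\|W\|_{L^2(B_1^+)}+\|\psi\|_{C^{1,3/4}}\big)$.

(ii) Let $\psi\in C^{2,1/2}(B_1)$, and let $x\in B_{1/4}$ be a free boundary point. Then either $x$ is regular and $\{W=\psi\}$ is a $C^{1,\alpha}$ subgraph near $x$, or
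\[
|W(X,s)-\psi(X)|\le C\big(|X-x|^2+s^2\big)\quad\text{in }B_{1/2}^+.
\]
Here $C$ depends only on $d$, $\|W\|_{L^2}$ and $\|\psi\|_{C^{2,1/2}}$.
\end{proposition}

Part (i) is in \cite{RS1}. In (ii), the truncated frequency of \cite{CSS,GR} tends either to $3/2$ or to a value at least $2$, by \cite{ACS}. The first case is treated in \cite{GPS}, and in the second the growth bound follows from the monotonicity of the frequency. In the second case, rescaling (i) also gives
\begin{equation}\label{ds}
|\partial_sW(X,0)|\le C|X-x|\quad\text{near }x.
\end{equation}

\subsection{Scalar formulation on the boundary}

The next two lemmas are proved in the appendix. The first is the reduction to the boundary, as in \cite{Schu}, written in conformal coordinates.

\begin{lemma}\label{red}
Every point of $\Sigma$ is the center of a coordinate ball $B_4\Subset\Sigma$ for which there exist a smooth function $\beta>0$, a cutoff $0\le\chi\in C_c^\infty(B_4)$ equal to $1$ on $B_3$, and an operator $Q$ with symbol in $S^0_{1,0}$, such that the following holds. If $V\in\V$ solves the homogeneous Lam\'e system and has traction $\sigma\nu$ on $\Sigma$, then
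\[
\beta\sigma=(|D|+Q)(\chi\,TV)+\mathcal RV\quad\text{in }B_2,
\]
where $\mathcal R$ is linear and $\|\mathcal RV\|_{C^j(B_2)}\le C_j\|V\|_\V$ for every $j$.
\end{lemma}

We call such a ball a \emph{chart}. We say that $x\in\Sigma$ is \emph{$M$-flat} if
\[
u(X)\le M|X-x|^2\quad\text{and}\quad p(X)\le M|X-x|\qquad\text{for }X\in\Sigma,\ |X-x|\le1/M.
\]
It is \emph{flat} if this holds for some $M$.

\begin{lemma}\label{reg}
We have $u\in C^{1,1/2}_{\rm loc}(\Sigma)$ and $p\in C^{1/2}_{\rm loc}(\Sigma)$, and in every chart
\begin{equation}\label{G}
|D|(\chi u)=\beta p+G\quad\text{in }B_2,\qquad G\in C^{1,1/2}(B_2).
\end{equation}
Near a regular point the contact zone is a $C^{1,\alpha}$ subgraph. For compact $K\subset\Sigma$, all points of $\Deg(g)\cap K$ are $M$-flat for some $M$. This $M$ and the local H\"older norms are uniformly bounded when $\|g\|_{C^5}$ is.
\end{lemma}

Our perturbations are generated by surface loads. For $h\in C_c^\infty(\Sigma)$, define $U_h\in\V$ by $\E(U_h,V)=\int_\Sigma h\,TV$ for all $V\in\V$. It is smooth up to the boundary away from $\overline{\Gamma_0}$. Let $Sh\in C^\infty(\partial\Omega)$ be $U_h\cdot\nu$, multiplied by a fixed cutoff that equals $1$ on $\overline\Sigma$ and vanishes near $\overline{\Gamma_0}$. The map $S$ is injective, since $\int h\,Sh=\|U_h\|_\V^2$.

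Let $U$ solve \eqref{sig} for the gap $g+Sh$, and put $\hat U:=U-U_h$. Then $u=g-T\hat U$, and $\hat U$ has traction $-(p+h)\nu$ on $\Sigma$. Thus, in a chart,
\begin{equation}\label{local}
(|D|+Q)(\chi u)=\beta p+\beta h+F,\qquad F:=(|D|+Q)(\chi g)+\mathcal R\hat U.
\end{equation}
Moreover $\E(\hat U,V-\hat U)+\int h\,T(V-\hat U)\ge0$ whenever $TV\le g$.

Given two pairs $(g_i,h_i)$, choose $Y\in\V$ with $TY=g_1-g_2$ and $\|Y\|_\V\le C\|g_1-g_2\|_{C^5}$. Test the two variational inequalities with $\hat U_2+Y$ and $\hat U_1-Y$, and add them. For $Z:=\hat U_1-\hat U_2$ this gives
\begin{equation}\label{energy}
\|Z\|_\V^2\le\E(Z,Y)+\int_\Sigma(h_1-h_2)(u_1-u_2).
\end{equation}

\section{A weighted inequality for the half-Laplacian}\label{s3}

Let us denote
\[
\|v\|_*^2:=\int_{\R^d}v^2|y|^{-d-3}\,dy,\qquad\omega_\ep(y):=|y|^{-d-3+2\ep}.
\]
In this section $v\in C^{1,1/2}(\R^d)$ is supported in $\overline{B_R}$ with $R\le1$, and $\ell$ is an affine function such that
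\begin{equation}\label{hyp}
v=O(|y|^2)\quad\text{and}\quad|D|v-\ell=O(|y|)\qquad\text{as }y\to0.
\end{equation}
Our goal is the following estimate.

\begin{proposition}\label{key}
Assume \eqref{hyp} and $\int_{B_1}(|D|v-\ell)^2|y|^{-d-2}\,dy<\infty$. Then
\[
\liminf_{\ep\downarrow0}\int v\,(|D|v-\ell)\,\omega_\ep\,dy\ \ge\ c\,\big(|\ell|^2+R^{-1}\|v\|_*^2\big),
\]
where $c>0$ depends only on $d$.
\end{proposition}

Before proving it we give two lemmas on the Mellin symbol of $|D|$.

\subsection{The Mellin symbol}

Set $f:=|D|v-\ell\mathbf 1_{B_1}$. Let $\Theta$ run through a real orthonormal basis of spherical harmonics on $S^{d-1}$, and let $l$ be its degree. Define
\[
\hat v_\Theta(z):=\int v\,\Theta\big(\tfrac y{|y|}\big)|y|^{-d-z}\,dy,\qquad
\hat f_\Theta(z):=\int f\,\Theta\big(\tfrac y{|y|}\big)|y|^{1-d-z}\,dy.
\]
Both are holomorphic for $-d<\Re z<2$, by \eqref{hyp} and since $f=O(|y|^{-d-1})$ at infinity. Put
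\[
a_\Theta:=\int_{S^{d-1}}\ell(0)\,\Theta,\qquad b_\Theta:=\int_{S^{d-1}}(\nabla\ell\cdot\theta)\,\Theta(\theta)\,d\theta.
\]
These vanish unless $l=0$ and $l=1$, respectively. Finally, let
\[
P(\zeta):=\frac{\Gamma(\zeta+\frac12)}{\Gamma(\zeta)},\qquad
m_l(z):=2\,P\Big(\frac{l-z}2\Big)\,P\Big(\frac{l+z+d-1}2\Big).
\]

\begin{lemma}\label{mellin}
As meromorphic functions in $-d<\Re z<2$,
\begin{equation}\label{mel}
\hat f_\Theta=m_l\,\hat v_\Theta-\frac{a_\Theta}{1-z}-\frac{b_\Theta}{2-z}.
\end{equation}
\end{lemma}

\begin{proof}
For $1-d<\Re z<0$, the formula for the Fourier transform of $|y|^z\Theta$ (see \cite[Ch.~IV, Thm.~4.1]{SW}) gives $|D|(|y|^z\Theta)=m_l(z)|y|^{z-1}\Theta$. Since $m_l(1-d-z)=m_l(z)$, pairing $|D|v$ with $|y|^{1-d-z}\Theta$ gives $m_l\hat v_\Theta$. The pairing of $\ell\mathbf 1_{B_1}$ with the same function is $a_\Theta/(1-z)+b_\Theta/(2-z)$. We conclude by analytic continuation.
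\end{proof}

\begin{lemma}\label{symbol}
Let $z=2-\ep+i\tau$ with $0\le\ep\le\frac12$. The following hold with constants depending only on $d$.

(i) For $l\ne1$ we have $\Re m_l(z)\ge c\min\{\tau^2,1\}$. Also $|m_0(2-\ep)|\le C\ep$.

(ii) We have $m_1(z)=-\dfrac{c_1}{2-z}+n_1(z)$ with $c_1>0$, where $n_1$ is continuous and
\[
|n_1(z)|\le C(1+|\tau|),\qquad\Re n_1(2+i\tau)\ge c.
\]
Moreover $|m_1(z)|\ge c(1+|\tau|)$ and $|(2-z)m_1(z)|\ge c(1+|\tau|)^2$.
\end{lemma}

\begin{proof}
By conjugation and continuity we may take $\tau>0$.

\emph{Step 1.} We first show that
\begin{equation}\label{arg}
\tfrac12\arg\zeta\le\arg P(\zeta)\le\tfrac12\arg\big(\zeta-\tfrac12\big)\qquad\text{for }\Re\zeta\ge0,\ \Im\zeta>0.
\end{equation}
Let $\theta_j:=\arg(\zeta+\frac j2)-\arg(\zeta+\frac{j+1}2)$. These are the angles under which receding segments of equal length are seen, so $\theta_{-1}\ge\theta_0\ge\theta_1\ge\dots\ge0$. Euler's product for $\Gamma$ gives $\arg P(\zeta)=\sum_{j\ge0}\theta_{2j}$. Comparing each term with its two neighbors yields \eqref{arg}. By Stirling's formula, we also have $|P(\zeta)|\asymp|\zeta|^{1/2}$ for $\Re\zeta\ge\frac14$.

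\emph{Step 2.} Let $l\ge3$. Both arguments of $P$ in $m_l$ have real part at least $\frac12$, and their imaginary parts have opposite signs. By \eqref{arg}, $|\arg m_l|\le\pi/4$. Hence $\Re m_l\ge c$.

\emph{Step 3.} Let $l\le2$. The reflection formula gives
\[
m_l(z)=2\tan\Big(\frac{\pi(l-z)}2\Big)A_l(z),\qquad
A_l(z):=P\Big(\frac{z+1-l}2\Big)P\Big(\frac{z+l+d-1}2\Big).
\]
Here $|A_l|\asymp1+\tau$. By \eqref{arg},
\[
c\min\{\tau,1\}\le\arg A_l\le\tfrac12\big(\arg(z-l)+\arg(z+l+d-2)\big)\le\tfrac\pi2.
\]
The last inequality holds because the real parts of $z-l$ and $z+l+d-2$ have a positive sum. Thus $\Re A_l\ge0$ and $\Im A_l\ge c\min\{\tau,1\}$.

For $l=0,2$ the tangent equals
\[
\frac{\sin\pi\ep-i\sinh\pi\tau}{\cos\pi\ep+\cosh\pi\tau},
\]
and (i) follows.

For $l=1$ it equals $-\cot(\frac\pi2(2-z))$, which has modulus at least $1$. This gives the bounds on $|m_1|$, $|(2-z)m_1|$ and $|n_1|$ in (ii), with $c_1=\frac4\pi A_1(2)$. On the line $\ep=0$ the polar part is purely imaginary, so
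\[
\Re n_1=\Re m_1=2\coth(\pi\tau/2)\Im A_1\ge c.\qedhere
\]
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition \ref{key}]
Replacing $v$ by $R^{-2}v(R\,\cdot)$, we may assume $R=1$. By Plancherel's theorem on the sphere and in the variable $t=-\log|y|$,
\[
\int vf\omega_\ep=\sum_\Theta I_\Theta(\ep),\qquad
I_\Theta(\ep):=\frac1{2\pi}\int_\R\Re\big(\overline{\hat v_\Theta}\,\hat f_\Theta\big)(2-\ep+i\tau)\,d\tau.
\]
Write $\hat v_\Theta(z)=\int V_\Theta(t)e^{-(2-z)t}\,dt$. The function $V_\Theta$ is bounded and supported in $t\ge0$, and
\[
\|v\|_*^2=\sum_\Theta\int V_\Theta^2e^{-t}\,dt.
\]

\emph{Step 1: the modes $l\ne1$.} For $\Re z>1$, the term $-a_\Theta/(1-z)$ in \eqref{mel} is the transform of a function supported in $\{|y|\ge1\}$. It therefore does not contribute to $I_\Theta$. By Lemma \ref{symbol}(i) and the inequality $|\frac{2-z}{3-z}|^2\le\ep^2+\min\{\tau^2,1\}$,
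\[
I_\Theta(\ep)\ge c\int_{\Re z=2-\ep}\Big(\Big|\frac{2-z}{3-z}\Big|^2-\ep^2\Big)|\hat v_\Theta|^2\,d\tau.
\]
The terms with $\ep^2$ add up to at most $C\ep^2\int v^2|y|^{-d-4+2\ep}=O(\ep)$.

The function $\frac{2-z}{3-z}\hat v_\Theta$ is the transform of $V_\Theta-(e^{-t}\mathbf 1_{t>0})*V_\Theta$, which is supported in $t\ge0$. Its $L^2$ norm on the line $\Re z=2-\ep$ is thus at least its norm on the line $\Re z=\frac32$, where $|\frac{2-z}{3-z}|\ge\frac13$. Hence
\[
\liminf_{\ep\downarrow0}\sum_{l\ne1}I_\Theta(\ep)\ge c\sum_{l\ne1}\int V_\Theta^2e^{-t}\,dt.
\]

\emph{Step 2: the modes $l=1$.} We drop the index $\Theta$. By the integrability assumption, $\hat f$ is bounded in $L^2$ on the lines $\frac32\le\Re z<2$. By \eqref{mel} and Lemma \ref{symbol}(ii), so is
\[
(1+|\tau|)\hat v=\frac{1+|\tau|}{m_1}\Big(\hat f+\frac b{2-z}\Big).
\]
Therefore $V\in H^1(\R)$, and the function
\[
\hat f-n_1\hat v=-\frac{b+c_1\hat v}{2-z}
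\]
is bounded in $L^2$ on these lines as well. It is the transform of
\[
J(t):=-\Big(b+c_1\int_0^tV\Big)\mathbf 1_{t>0}.
\]
Thus $J\in H^1(0,\infty)$, with $J(0)=-b$ and $J'=-c_1V$. We may now let $\ep\downarrow0$, and we obtain
\[
\lim_{\ep\downarrow0}I(\ep)=\int_0^\infty VJ\,dt+\frac1{2\pi}\int_{\Re z=2}(\Re n_1)|\hat v|^2\,d\tau
\ge\frac{b^2}{2c_1}+c\int V^2\,dt.
\]

\emph{Step 3.} The two steps control $|\nabla\ell|^2+\|v\|_*^2$. Finally,
\[
|\ell(0)|=\big||D|v(0)\big|\le C\int|v||y|^{-d-1}\le C\|v\|_*.\qedhere
\]
\end{proof}

The integrability assumption of Proposition \ref{key} will come from the sign of the pressure.

\begin{lemma}\label{dini}
If $x\in B_1$ is a flat point in a chart, then $\int_{B_1}p(x+y)^2|y|^{-d-2}\,dy<\infty$.
\end{lemma}

\begin{proof}
Let $v$ be $u(x+\cdot)$ times a cutoff supported in $B_1$ and equal to $1$ near $0$. By \eqref{G}, there is an affine function $\ell$ such that
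\[
|D|v=(\beta p)(x+\cdot)+\ell+O(|y|^{3/2})\quad\text{near }0.
\]
In particular \eqref{hyp} holds. Apply \eqref{mel} with $l=0$ and $z=2-\ep$. Since $m_0(2-\ep)=O(\ep)$ and $\hat v_\Theta(2-\ep)=O(1/\ep)$, the integral $\int f|y|^{-d-1+\ep}$ stays bounded as $\ep\downarrow0$. As $p\ge0$, monotone convergence gives $\int_{B_1}p(x+y)|y|^{-d-1}<\infty$. We conclude using $p(x+y)\le C|y|$.
\end{proof}

\section{Comparing two flat points}\label{s4}

\subsection{Choice of the perturbations}

Fix a chart and two parameters $\rho\in(0,\frac1{10})$ and $\Lambda\ge1$. Take $\eta\in C_c^\infty(B_{5\rho})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{4\rho}$, and define the $(d+1)$-dimensional space
\[
\mathcal A:=\{\beta^{-1}\eta\ell:\ \ell\text{ affine}\}.
\]
These loads add an affine function to the right-hand side of \eqref{local} near $0$. The response of the surrounding region could cancel their effect, so we add further loads that hold this region almost fixed.

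Let $O:=B_4\setminus\overline{B_\rho}$. Since $H^{1/2}(B_4)$ embeds compactly in $L^2$, there is an orthogonal projection $\Pi$ of $L^2(\Sigma)$ onto a finite-dimensional subspace of $C_c^\infty(O)$ such that
\begin{equation}\label{Pi}
\|\Pi w-\mathbf 1_Ow\|_{L^2}\le\Lambda^{-2}\|w\|_{H^{1/2}(B_4)}.
\end{equation}

\begin{proposition}\label{two}
One can choose $\rho$ and $\Lambda$, depending only on the body and the chart, so that the following holds. Let $\mathcal H=\mathcal A\oplus\mathcal H'$ be a finite-dimensional subspace of $C_c^\infty(\Sigma)$ containing the range of $\Pi$, equipped with a norm $|\cdot|$. For $i=1,2$, let $h_i\in\mathcal H$ and $\|g_i\|_{C^5},|h_i|\le M$, and let $x_i\in\overline{B_{\rho/2}}$ be $M$-flat for the gap $g_i+Sh_i$. Denote by $k_i$ the $\mathcal H'$ component of $h_i+\Lambda\Pi u_i$. Then
\[
|h_1-h_2|\le C\big(|x_1-x_2|+|k_1-k_2|+\|g_1-g_2\|_{C^5}\big),
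\]
where $C$ depends only on the body, the chart, $\mathcal H$, $\mathcal H'$ and $M$.
\end{proposition}

To measure the error terms we use the norm
\[
[E]:=|\ell_E|+\|(E-\ell_E)\mathbf 1_{B_1}\|_*,
\]
where $\ell_E$ is the unique affine function, if there is one, for which the second term is finite. Clearly $[E]\le C\|E\|_{C^2(B_1)}$. We also need the following lemma, proved in the appendix.

\begin{lemma}\label{zero}
If $Q$ has symbol in $S^0_{1,0}$ and $w$ is supported in $B_5$, then $[Qw]\le C\|w\|_*$. The constant is bounded by a fixed seminorm of the symbol.
\end{lemma}

\subsection{Estimate of the difference}

\begin{proof}[Proof of Proposition \ref{two}]
Set
\[
e:=|x_1-x_2|+|k_1-k_2|+\|g_1-g_2\|_{C^5},\qquad w_0:=u_1-u_2.
\]
By the definition of $k_i$, there is an affine function $\ell$ such that
\begin{equation}\label{dh}
h_1-h_2=\beta^{-1}\eta\ell+(k_1-k_2)-\Lambda\Pi w_0.
\end{equation}
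Let $\delta:=|\ell|$. Constants called $C_0$ depend only on the body and the chart. Those called $C_\rho$ may also depend on $\rho$, and those called $C$ also on $\Lambda$, $\Pi$, $\mathcal H$, $\mathcal H'$ and $M$.

\emph{Step 1: energy estimate.} We insert \eqref{dh} into \eqref{energy} and use $\|w_0\|_{L^2(\Sigma)}\le C_0\|Z\|_\V+Ce$. This gives
\begin{equation}\label{en2}
\|Z\|_\V+\Lambda^{1/2}\|\Pi w_0\|_{L^2}\le C_0\rho^{d/2}\delta+Ce.
\end{equation}
By \eqref{dh} and \eqref{en2}, it suffices to prove $\delta\le Ce$.

Assume on the contrary that $e<\kappa\delta$, with $\kappa$ small. We write $\gamma$ for any quantity of the form $C_\rho\Lambda^{-1/2}+C\kappa$. We will choose first $\rho$, then $\Lambda$, and last $\kappa$, so $\gamma\le1$ can be made as small as we wish. From \eqref{Pi} and \eqref{en2},
\begin{equation}\label{out0}
\|w_0\|_{H^{1/2}(B_4)}\le C_0\delta,\qquad
\|w_0\|_{L^2(O)}+\Lambda\|\Pi w_0-\mathbf 1_Ow_0\|_{L^2}\le\gamma\delta.
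\end{equation}

\emph{Step 2: the equation for the recentered difference.} Define
\[
\bar u_i:=(\chi u_i)(x_i+\cdot),\qquad w:=\bar u_1-\bar u_2,\qquad
q:=(\beta p_1)(x_1+\cdot)-(\beta p_2)(x_2+\cdot).
\]
Complementarity gives
\begin{equation}\label{sign}
wq\le0\quad\text{in }B_1.
\end{equation}
Since $\chi u_2$ is Lipschitz, we have
\begin{equation}\label{shift}
|w-(\chi w_0)(x_1+\cdot)|\le Ce.
\end{equation}
Split $w=w_{\rm in}+w_{\rm out}$, where $w_{\rm in}:=w\mathbf 1_{B_{3\rho/2}}$. By \eqref{out0} and \eqref{shift},
\begin{equation}\label{out}
\|w\|_{L^2}\le C_0\delta,\qquad\|w_{\rm out}\|_{L^2}\le\gamma\delta.
\end{equation}
Fix a cutoff $0\le\zeta\le1$ in $C_c^\infty(B_{3\rho})$, equal to $1$ on $B_{2\rho}$, and let $v:=\zeta w$. Then $\|w\|_*\le\|v\|_*+\gamma\delta$.

Let $Q_i$ be the conjugate of $Q$ under translation by $x_i$. Subtracting the two translated equations \eqref{local} and using \eqref{dh}, we find
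\begin{equation}\label{eqw}
|D|w=q-\Lambda(\beta\Pi w_0)(x_1+\cdot)+\ell(x_1+\cdot)+E\quad\text{in }B_{3\rho},
\end{equation}
where
\begin{align*}
E:={}&-Q_1w-(Q_1-Q_2)\bar u_2+\big(F_1-F_2+\beta(k_1-k_2)\big)(x_1+\cdot)\\
&+(\beta h_2+F_2)(x_1+\cdot)-(\beta h_2+F_2)(x_2+\cdot).
\end{align*}
The symbol of $Q_1-Q_2$ is $O(e)$ in $S^0_{1,0}$, and $\|\bar u_2\|_*\le C$ by flatness. Lemma \ref{zero} therefore bounds the first two terms by $C_0\|w\|_*+Ce$ in the norm $[\,\cdot\,]$. The others are bounded in $C^2(B_1)$ by $C_0\|Z\|_\V+Ce$. With \eqref{en2}, this gives
\begin{equation}\label{Ebd}
[E]\le C_0\|v\|_*+C_0\rho^{d/2}\delta+\gamma\delta.
\end{equation}

\emph{Step 3: localization.} The commutator $\mathcal C:=\zeta|D|-|D|\zeta$ is bounded on $L^2$, with norm at most $C_\rho$. The function $\mathcal Cw_{\rm in}=(\zeta-1)|D|w_{\rm in}$ vanishes in $B_{2\rho}$. The function $E':=\mathcal Cw_{\rm out}$ has $C^2(B_\rho)$ norm at most $C_\rho\|w_{\rm out}\|_{L^2}$. Hence $[E']\le\gamma\delta$.

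From $|D|v=\zeta|D|w-\mathcal Cw$ and \eqref{eqw} we obtain
\begin{equation}\label{eqv}
|D|v-\ell_*=\zeta q-\Lambda\zeta\,(\beta\Pi w_0)(x_1+\cdot)+E_1+E_2\quad\text{in }B_1,
\end{equation}
with
\begin{align*}
\ell_*&:=\ell(x_1+\cdot)+\ell_E-\ell_{E'},\\
E_1&:=\zeta(E-\ell_E)-(E'-\ell_{E'}),\\
E_2&:=(\zeta-1)\big(\ell(x_1+\cdot)+\ell_E\big)-\mathcal Cw_{\rm in}.
\end{align*}
Here $E_2=0$ in $B_{2\rho}$, and
\[
\|E_1\mathbf 1_{B_1}\|_*\le[E]+\gamma\delta,\qquad\|E_2\|_{L^2(B_1)}\le C_\rho(\delta+\|v\|_*).
\]

Let us check that Proposition \ref{key} applies to $v$ and $\ell_*$. Near $0$ we have $|D|v-\ell_*=q+E_1$, which lies in $L^2(|y|^{-d-2}dy)$ by Lemma \ref{dini}. By \eqref{G}, the function $|D|v-q$ is $C^{1,1/2}$ near $0$. Together with the flatness of $x_1$ and $x_2$, these facts give \eqref{hyp}.

\emph{Step 4: the weighted estimate.} We multiply \eqref{eqv} by $v\omega_\ep$, integrate, and bound the four terms on the right uniformly in $\ep$.

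The first term is nonpositive by \eqref{sign}.

The second term lives in $\{|y|\ge\rho/2\}$, where $\omega_\ep\le C_\rho$. By \eqref{out0} and \eqref{shift}, we may replace $(\Pi w_0)(x_1+\cdot)$ by $\mathbf 1_O(x_1+\cdot)\,w$, with an error of at most $\gamma\delta^2$. After this replacement the term is nonpositive.

The third term is at most $\|v\|_*([E]+\gamma\delta)$.

The fourth term involves only $w_{\rm out}$, so by \eqref{out} it is at most $\gamma\delta(\delta+\|v\|_*)$.

Let $\mathcal X:=|\ell_*|+\rho^{-1/2}\|v\|_*$. Proposition \ref{key} with $R=3\rho$, together with \eqref{Ebd}, now yields
\[
c\,\mathcal X^2\le C_0\rho\,\mathcal X^2+C_0\rho^{d/2}\delta\,\mathcal X+\gamma\delta(\delta+\mathcal X).
\]
For small $\rho$ the first term on the right is absorbed, and so $\mathcal X\le C_0(\rho^{d/2}+\gamma^{1/2})\delta$. By the definition of $\ell_*$ and \eqref{Ebd},
\[
\delta\le2|\ell(x_1+\cdot)|\le2\big(|\ell_*|+[E]+[E']\big)\le C_0\big(\rho^{d/2}+\gamma^{1/2}\big)\delta.
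\]
This is a contradiction once $\rho$ is small, then $\Lambda$ large, and then $\kappa$ small. Only the choice of $\kappa$ depends on $\mathcal H$, $\mathcal H'$ and $M$. Hence $\delta\le e/\kappa$.
\end{proof}

\section{Proof of the main result}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $K$ by finitely many of the balls $B_{\rho/2}$ given by Proposition \ref{two}. Let $\mathcal H$ be the sum of the corresponding spaces $\mathcal A$ and of the ranges of the corresponding projections $\Pi$. We set $\mathcal W:=S\mathcal H$ and $N:=\dim\mathcal H=\dim\mathcal W$. It suffices to argue in one of the balls. There we write $\mathcal H=\mathcal A\oplus\mathcal H'$, so that $\dim\mathcal H'=N-d-1$.

\emph{Step 1: proof of (a).} Fix $g$. For $M\ge\|g\|_{C^5}$ let
\[
\mathcal S_M:=\big\{(x,h)\in\overline{B_{\rho/2}}\times\mathcal H:\ |h|\le M,\ x\text{ is $M$-flat for }g+Sh\big\}.
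\]
By Proposition \ref{two}, the map $(x,h)\mapsto(x,k)\in\R^d\times\mathcal H'$ is injective on $\mathcal S_M$ and has a Lipschitz inverse. Its image is bounded. So $\mathcal S_M$ is a Lipschitz image of a bounded subset of $\R^{N-1}$. Therefore $\mathcal S_M$ and its projection to $\mathcal H$ have finite $(N-1)$-dimensional measure. By Lemma \ref{reg}, when $h$ ranges over a bounded set, all the degenerate points in the ball belong to a single $\mathcal S_M$. This proves (a).

\emph{Step 2: proof of (b).} Define in the same way the set of triples $(t,x,h)$ such that $x$ is $M$-flat for $g^t+Sh$. Since the path is Lipschitz, this set is a Lipschitz image of a bounded subset of $[0,1]\times\R^d\times\mathcal H'\subset\R^N$. It thus has finite $N$-dimensional measure. By Eilenberg's inequality \cite[2.10.25]{Fed}, its fiber over almost every $h\in\mathcal H$ is finite. Lemma \ref{reg} then gives (b).

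\emph{Step 3: proof of (c).} Let $\mathcal G$ be the set of smooth gaps that have no flat point in $K$. Applying Step 1 for all integers $M$, we see that $g+\varphi\in\mathcal G$ for every smooth $g$ and almost every $\varphi\in\mathcal W$. So $\mathcal G$ is dense.

Suppose now that $g_j\to g$ in $C^5$ and that $x_j\in\Deg(g_j)\cap K$, with $x_j\to x$. By \eqref{energy} and the bounds of Lemma \ref{reg}, the functions $u_j$ and $p_j$ converge to $u$ and $p$ locally uniformly. The points $x_j$ are $M$-flat with a common $M$, so $x$ is flat for $g$. Hence every element of $\mathcal G$ has a neighborhood in which $\Deg\cap K=\emptyset$. The last assertion of (c) follows by exhausting $\Sigma$ with countably many compact sets.
\end{proof}

\appendix

\section{Operators of order zero and auxiliary proofs}

We use the standard properties of operators with symbol in $S^0_{1,0}$; see \cite[Ch.~VI]{Ste}. They are bounded on $L^r$ for $1<r<\infty$, and on H\"older spaces of noninteger order. Off the diagonal, their kernels satisfy $|\partial_x^\alpha k(x,y)|\le C|x-y|^{-d-|\alpha|}$.

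\begin{proof}[Proof of Lemma \ref{red}]
The Dirichlet-to-Neumann map $\mathcal N$ of the Lam\'e system is a classical elliptic pseudodifferential operator of order one on $\partial\Omega$. Its principal symbol is that of the half-space with frozen coefficients; see \cite{NU}. Let $\mathcal N^-$ be a parametrix. By Boussinesq's solution of the half-space problem, the scalar operator $\sigma\mapsto\nu\cdot\mathcal N^-(\sigma\nu)$ has principal symbol
\[
\frac{\lambda+2\mu}{2\mu(\lambda+\mu)}\,\frac1{|\xi|_{\partial\Omega}}.
\]
In conformal coordinates this equals $\beta(x)/|\xi|$, with $\beta>0$ smooth.

Take $\chi_1\in C_c^\infty(\Sigma)$ equal to $1$ near $\overline{B_4}$. By pseudolocality, $TV=\nu\cdot\mathcal N^-(\chi_1\sigma\nu)$ near $\overline{B_4}$, up to a smooth function that depends linearly and continuously on $V\in H^1$. We multiply by $\chi$ and apply a parametrix of the scalar operator, whose principal symbol is $|\xi|/\beta$. Using pseudolocality once more, we obtain the stated formula in $B_2$. The low-frequency part of $|D|$ is smoothing, and we include it in $\mathcal R$.
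\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
We have $\|U\|_\V\le C\|g\|_{C^5}$ by minimality. In a chart, \eqref{local} with $h=0$ gives the equation in \eqref{G}, with $G=F-Q(\chi u)$ and $F\in C^3(B_2)$. Write $v:=\chi u\in H^{1/2}(\R^d)$.

\emph{Step 1.} We prove the Lewy--Stampacchia type bound $0\le\beta p\le|G|$ in $B_2$. Let $0\le\phi\in C_c^\infty(B_2)$ and $\vartheta:=(1-v/\ep)_+$. Since $0\le1-\vartheta\le v/\ep$, complementarity gives $\langle\beta p,\phi\rangle=\langle\beta p,\phi\vartheta\rangle$.

If $v(x)>v(y)$, then $(\phi\vartheta)(x)-(\phi\vartheta)(y)\le(\phi(x)-\phi(y))\vartheta(x)$, and the right side vanishes unless $v(x)<\ep$. Hence
\[
\langle|D|v,\phi\vartheta\rangle\le C\iint\frac{\min\{\ep,|v(x)-v(y)|\}\,|\phi(x)-\phi(y)|}{|x-y|^{d+1}}\,dx\,dy.
\]
This tends to $0$ with $\ep$, by dominated convergence. Therefore $\langle\beta p,\phi\rangle\le\int|G|\phi$.

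\emph{Step 2.} If $u\in L^r_{\rm loc}(\Sigma)$ with $2\le r<\infty$, then $G\in L^r(B_2)$ in every chart. By Step 1 and elliptic regularity, $u\in W^{1,r}_{\rm loc}(\Sigma)$. Iterating with the Sobolev embedding, we find that this holds for all $r<\infty$. In particular $G\in C^{3/4}(B_2)$.

Take $\chi_2\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and set $\psi:=-|D|^{-1}(\chi_2G)\in C^{1,3/4}$. The harmonic extension $W$ of $v+\psi$ satisfies $W-\psi=u$ and $-\partial_sW=\beta p$ on $B_1$. Proposition \ref{known}(i) gives $u\in C^{1,1/2}_{\rm loc}$ and $p\in C^{1/2}_{\rm loc}$.

It follows that $G\in C^{1,1/2}$ and $\psi\in C^{2,1/2}$. The remaining assertions are then Proposition \ref{known}(ii) and \eqref{ds}. All the estimates are uniform when $\|g\|_{C^5}$ is bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{zero}]
For $j\ge-2$ let $r_j:=2^{-j}$ and $A_j:=\{r_j\le|y|<2r_j\}$. Put $w_j:=w\mathbf 1_{A_j}$ and $n_j:=\|w_j\|_*$. Then $\|w_j\|_{L^1}\le Cr_j^{d+3/2}n_j$.

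The function $Qw_j$ is smooth near $0$. By the kernel bounds, its first-order Taylor polynomial $\ell_j$ satisfies
\[
|\ell_j(0)|\le Cr_j^{3/2}n_j,\qquad|\nabla\ell_j|\le Cr_j^{1/2}n_j.
\]
On the annulus $A_i$ the same bounds give
\[
|Qw_j-\ell_j|\le
\begin{cases}
Cr_i^2\,r_j^{-1/2}n_j&\text{if }i\ge j+2,\\
Cr_i\,r_j^{1/2}n_j&\text{if }i\le j-2.
\end{cases}
\]
For $|i-j|\le1$ we use instead the $L^2$ boundedness of $Q$. In all cases,
\[
\|(Qw_j-\ell_j)\mathbf 1_{A_i}\|_*\le C\,2^{-|i-j|/2}n_j.
\]
Let $\ell:=\sum_j\ell_j$. The Cauchy--Schwarz inequality and Young's inequality for sequences give
\[
|\ell|+\|(Qw-\ell)\mathbf 1_{B_1}\|_*\le C\Big(\sum_jn_j^2\Big)^{1/2}=C\|w\|_*.\qedhere
\]
\end{proof}

\end{document}
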